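\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[letterpaper,hmargin=1.2in,vmargin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bV}{\mathbb V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
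\newcommand{\cZ}{\mathcal Z}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfz}{\mathsf z}
\newcommand{\sK}{\mathsf K}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\bn}{\boldsymbol\nu}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\title[Multiple $q$-zeta values and parity]{Multiple $q$-zeta values and parity for Hilbert schemes of points on surfaces and threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Reduced generating series of tautological integrals over the Hilbert schemes of points of a projective surface are known to be quasimodular when the canonical class is numerically trivial. We remove the condition on the canonical class and then raise the dimension. For surfaces, we prove Okounkov's multiple $q$-zeta value conjecture together with its parity assertion, equivariantly and for every twist of the tangent bundle. For toric threefolds, we prove that all reduced equivariant descendent series of the Hilbert schemes of points are polynomials in multiple $q$-zeta values of odd weight, with an explicit weight bound. The surface series are determined by the absence of poles in the solution of a $q$-difference equation. They determine in turn a wall-crossing operator, which computes the threefold series.
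\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a smooth quasi-projective complex surface with an action of a torus $T$ whose fixed locus is compact. A projective surface with the trivial action is allowed. Integrals are defined by localization and take values in the fraction field of $H_T^*(\mathrm{pt},\Q)$. An equivariant line bundle $L$ gives a tautological bundle $L^{[n]}$ on the Hilbert scheme $X^{[n]}$. An equivariant line bundle $\cM$ gives the twisted tangent class $\cT(\cM)$, whose fiber at an ideal $I$ is $\chi(\cM)-\chi(I,I\otimes\cM)$. For a sequence $\gamma=(\gamma_n)$ of classes on the $X^{[n]}$, put
\begin{equation}\label{eq:series}
\langle\gamma\rangle=\sum_{n\ge0}q^n\int_{X^{[n]}}\gamma_n\,c_{2n}(\cT(\cM)),
\qquad
\langle\gamma\rangle'=\langle\gamma\rangle/\langle1\rangle .
\end{equation}
We write $\ch_k^L$ for the sequence $\ch_k(L^{[n]})$. When $\cM$ is a character of weight $m$, setting $m=1$ turns $c_{2n}(\cT(\cM))$ into the total Chern class of $X^{[n]}$.

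Okounkov's multiple $q$-zeta values \cite{Ok} are the series
\[
Z(s_1,\dots,s_l)=\sum_{n_1>\dots>n_l>0}\ \prod_{i=1}^l\sfz_{s_i}(q^{n_i}),\qquad s_i\ge2,
\]
where $Z(\emptyset)=1$ and
\begin{equation}\label{eq:letters}
\xi(u)=\frac{1+u}{1-u},\qquad
\sfz_{2j}(u)=\frac{u^j}{(1-u)^{2j}}=\Bigl(\frac{\xi^2-1}4\Bigr)^j,\qquad
\sfz_{2j+1}=\xi\,\sfz_{2j}.
\end{equation}
The weight of $Z(s_1,\dots,s_l)$ is $\sum s_i$. Let $\cQ_W$ be the $\Q$-span of the values of weights $W,W-2,W-4,\dots$. A product $\sfz_s\sfz_{s'}$ is a combination of $\sfz_{s+s'}$ and $\sfz_{s+s'-2}$, so
\begin{equation}\label{eq:product}
\cQ_W\subset\cQ_{W+2},\qquad \cQ_W\,\cQ_{W'}\subset\cQ_{W+W'} .
\end{equation}
A series with coefficients in a field containing $\Q$ is said to lie in $\cQ_W$ if it lies in the span of $\cQ_W$ over that field.

\begin{conjecture}[{\cite[Conjecture~2]{Ok}}]\label{conj}
Let $W=\sum_{i=1}^N(k_i+2)$. Then
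\[
\bigl\langle\ch_{k_1}^{L_1}\cdots\ch_{k_N}^{L_N}\bigr\rangle'\in\cQ_W+\cQ_{W-1}.
\]
If every $L_i$ is a square root of $K_X$, this series lies in $\cQ_W$.
\end{conjecture}

The second assertion is the parity statement. Okounkov takes all $L_i$ equal. He also allows a connected reductive group, which may be replaced by a maximal torus.

\begin{theorem}\label{thm:surface}
Both assertions of Conjecture~\ref{conj} hold.
\end{theorem}

The parity statement has a consequence in dimension three. For a smooth quasi-projective toric threefold $Y$, put
\[
\langle\gamma\rangle_{3}=\sum_{n\ge0}(-q)^n\int_{[Y^{[n]}]^{\mathrm{vir}}}\gamma_n,
\qquad
\langle\gamma\rangle'_3=\langle\gamma\rangle_3/\langle1\rangle_3 .
\]
The integrals are the equivariant Donaldson--Thomas integrals of \cite{MNOP}.

\begin{theorem}\label{thm:threefold}
For equivariant line bundles $L_1,\dots,L_N$ on $Y$,
\[
\bigl\langle\ch_{k_1}^{L_1}\cdots\ch_{k_N}^{L_N}\bigr\rangle'_3\in\sum\cQ_{e_1}\cdots\cQ_{e_l},
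\]
where the sum runs over $l\ge0$ and odd integers $e_1,\dots,e_l\ge3$ with $\sum_je_j\le\sum_i(2k_i+3)$.
\end{theorem}

Thus the threefold series are polynomials in multiple $q$-zeta values of odd weight. Okounkov \cite[Conjecture~3]{Ok} proposed a finer description, in terms of the single values $Z(2k+1)$ and their derivatives. We make no claim about that description, or about threefolds that are not toric.

Several cases of Conjecture~\ref{conj} precede this work. Carlsson and Okounkov \cite{CO} computed $\langle1\rangle$ and $\langle\ch_1^{\mathcal O}\rangle'$. Carlsson \cite{Ca} proved quasimodularity for $\C^2$ with opposite torus weights. Qin and Yu \cite{QY} treated projective surfaces modulo terms of lower weight, and Alhwaimel and Qin \cite{AQ} treated $\langle\ch_2^L\rangle'$. For projective $X$ with numerically trivial $K_X$, Alekseev, Chakravarty, Choi and Xu \cite{ACCX} proved Qin's conjecture that the series for the total Chern class is quasimodular of weight at most $W$. Other proofs are due to Hong-Minh and Mozgovoy \cite{HM} and to Wang and Zhou \cite{WZ}. Quasimodularity fails for general $K_X$, because $Z(3)$ occurs in $\langle\ch_1^{\mathcal O}\rangle'$. For arbitrary projective $X$, Mozgovoy \cite{Mo} proved membership in the larger algebra of bi-brackets.

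Theorem~\ref{thm:surface} follows from a statement about universal classes. Let $\Lambda=\Q[p_1,p_2,\dots]$ with $\deg p_k=k$, and let $\cI$ be the universal ideal sheaf on $X^{[n]}\times X$. For $f\in\Lambda$, define $f(\cI)$ by substituting $k!\ch_k(\cI)$ for $p_k$. For $\alpha\in H_T^*(X,\Q)$, put
\[
\sigma_f(\alpha)=\pr_{1*}\bigl(f(\cI)\,\pr_2^*\alpha\bigr).
\]

\begin{theorem}\label{thm:universal}
If $f_1,\dots,f_N\in\Lambda$ are homogeneous and their degrees sum to $W$, then
\[
\bigl\langle\sigma_{f_1}(\alpha_1)\cdots\sigma_{f_N}(\alpha_N)\bigr\rangle'\in\cQ_W .
\]
\end{theorem}

This also covers Chern characters of the tangent bundle, as conjectured by Wang and Zhou; see Corollary~\ref{cor:tangent}.

The proof uses no Fock-space traces. On $\C^2$ the series is a sum over partitions. We extend it to a sum over chains of partitions, which satisfies a $q$-difference equation in a new variable $w$. The equation has poles of unbounded order at $w=1$, but our solution has none, and this condition determines the original series. For infinitely many values of $m$, the equation is essentially trivial at $w=\infty$ and has a symmetry under $w\mapsto1/w$. The first property produces Okounkov's values and the second produces the parity. To reach $\C^3$, we regard the Hilbert schemes of $\C^2$ and $\C^3$ as two framings of one quiver. The wall-crossing operator does not depend on the framing, and the surface series determine it.

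Several ingredients come from earlier work. Our chains of length one are the torus-fixed perverse coherent sheaves on the blow-up, studied by Nakajima and Yoshioka \cite{NY}. Without insertions, the identity \eqref{eq:exchange} is a rational Kajihara--Noumi identity \cite{KN}; see \cite{OY} for the relation of such identities to wall-crossing. An operator similar to our $\Gamma(w)$ appears as a fermionic $R$-matrix in \cite{LV}. Deriving relations from the absence of poles is the method of Nekrasov \cite{Ne}. Proposition~\ref{prop:product} refines, by keeping track of parity, the theorem of Hirose, Maesaka and Watanabe \cite{HMW} that Bradley--Zhao values lie in Okounkov's algebra. The finite products in its proof are modeled on the finite sums of \cite{HMSW,HMW}, and the exchange of factors is borrowed from the isomonodromy theory of difference equations \cite{Bor}. Proposition~\ref{prop:wall} is a wall-crossing formula of the type developed in \cite{GJT}. Bojko \cite{Boj} used the device of recovering the wall-crossing terms from one known series.

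Section~\ref{sec:operators} constructs the operators that occur in the difference equation, and Section~\ref{sec:difference} derives the equation. Section~\ref{sec:products} evaluates ordered products. Sections~\ref{sec:proof} and~\ref{sec:threefolds} prove the theorems for surfaces and threefolds, and Section~\ref{sec:examples} gives examples.

\section{Shift operators on power sums}\label{sec:operators}

This section expresses certain difference operators, in any number of variables, as operators on $\Lambda$.

\subsection{The commuting family}

A \emph{class} is a power series $C=\sum_{k\ge0}p_k(C)z^k/k!$. Its \emph{rank} is $p_0(C)$, and $\overline C(z)=C(-z)$. A \emph{monomial} is a class $e^{cz}$. For finite lists of variables $a,b$, put
\[
C_{a,b}=\sum_ie^{a_iz}-\sum_je^{b_jz},\qquad
\Delta=\frac{\prod_{i<i'}(a_i-a_{i'})\prod_{j<j'}(b_j-b_{j'})}{\prod_{i,j}(a_i-b_j)} .
\]

\begin{lemma}\label{lem:H}
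There are commuting $\Q[p_0]$-linear operators $H_k$ on $\Lambda[p_0]$, of degree $-k$, such that for all $a,b$ and all $k\ge0$,
\[
(H_kf)(C_{a,b})=\Delta^{-1}\Bigl(\sum_i\partial_{a_i}^k-\sum_j(-\partial_{b_j})^k\Bigr)\bigl(\Delta\, f(C_{a,b})\bigr).
\]
\end{lemma}

\begin{proof}
Consider the rational function of $x$
\[
\frac1y\prod_i\frac{x-a_i+y}{x-a_i}\prod_j\frac{x-b_j}{x-b_j+y}\cdot f\bigl(C_{a,b}+e^{(x+y)z}-e^{xz}\bigr).
\]
Its residue at $a_i$ is $\Delta^{-1}e^{y\partial_{a_i}}(\Delta f)$, and its residue at $b_j-y$ is $-\Delta^{-1}e^{-y\partial_{b_j}}(\Delta f)$. The sum of the residues is the coefficient of $x^{-1}$ at infinity. This coefficient is a universal polynomial $H(y)f$ in $y,p_0,p_1,\dots$. If $f$ is homogeneous and $\deg y=1$, it is homogeneous of the same degree. Define $H_k$ by $H(y)=\sum_kH_ky^k/k!$. These operators commute because an element of $\Lambda[p_0]$ is determined by its values on the classes $C_{a,b}$.
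\end{proof}

From now on $p_0=1$, so $\Lambda$ is the ring of polynomial functions on classes of rank one. Then $H_0=1$ and $(e^{yH_1}f)(C)=f(e^{yz}C)$. Put $\Gamma(w)=\exp\bigl(-\sum_{d\ge1}w^dH(dm)/d\bigr)$. On functions of $C_{a,b}$, the lemma gives
\begin{equation}\label{eq:Gamma}
\prod_i(1-we^{m\partial_{a_i}})(\Delta f)=\prod_j(1-we^{-m\partial_{b_j}})\bigl(\Delta\,\Gamma(w)f\bigr).
\end{equation}
Since $\sum_{d\ge1}w^d=(\xi(w)-1)/2$, we have $\Gamma(w)=(1-w)e^{mH_1}\gamma(w)$, where
\begin{equation}\label{eq:gamma}
\gamma(w)=\exp\Bigl(-\frac m2H_1-\frac12\sum_{k\ge1}\frac{m^k}{k!}\,\xi_k(w)H_k\Bigr),
\qquad \xi_k=(w\partial_w)^{k-1}\xi(w).
\end{equation}
The identity $w\partial_w\xi=(\xi^2-1)/2$ shows that $\xi_k$ is a polynomial of degree $k$ in $\xi$, which vanishes at $\xi=\pm1$ when $k\ge2$. Moreover $\xi_k(1/w)=(-1)^k\xi_k(w)$. In particular
\[
\gamma(\infty)=1,\qquad\gamma(0)=e^{-mH_1}.
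\]

\subsection{The leading poles}

As $s\to0$, we have $\xi_k(e^s)=2(k-1)!\,(-s)^{-k}+O(1)$. The most singular terms of $\gamma(e^s)$ in each degree therefore add up to $\sK(-m/s)$, where
\[
\sK(x)=\sum_{k\ge0}\sK_kx^k=\exp\Bigl(-\sum_{k\ge1}\frac{x^k}kH_k\Bigr).
\]

\begin{lemma}\label{lem:onto}
For $W,k\ge1$, we have $\Lambda_W=\sK_k\Lambda_{W+k}+\Q\,p_1^W$.
\end{lemma}

\begin{proof}
When $b$ is empty, $\sK_k=(-1)^k\Delta^{-1}e_k(\partial_a)\Delta$, where $e_k$ is the elementary symmetric polynomial. The bialternant formula for Schur functions gives
\[
\sK_ks_\lambda=(-1)^k\sum_\nu\ \prod_{j:\,\nu_j<\lambda_j}(p_0+\lambda_j-j)\ s_\nu .
\]
Here $\lambda/\nu$ runs over vertical strips of size $k$, and rows are numbered from $1$. The identity holds for all large integers $p_0$, hence also for $p_0=1$.

Let $|\nu|=W$ and $\ell(\nu)\ge2$. Form $\lambda$ by appending $k$ parts equal to $1$. The coefficient of $s_\nu$ in $\sK_ks_\lambda$ is, up to sign, a product of numbers $2-j$ with $j\ge3$, so it is nonzero. Every other term has more rows than $\nu$. By descending induction on $\ell(\nu)$, the image of $\sK_k$ contains every $s_\nu$ with $\nu\ne(W)$. Finally, $s_{(W)}$ occurs in $p_1^W$.
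\end{proof}

\section{The difference equation}\label{sec:difference}

We now work on $\C^2$. The main results of the section are the equation \eqref{eq:difference} and its symmetry, Proposition~\ref{prop:symmetry}.

\subsection{The sum over partitions}

Let $t_1,t_2$ be the weights of the coordinate functions and $m$ the weight of $\cM$. Put $\Bbbk=\Q(t_1,t_2)$, $q_i=e^{t_iz}$ and $\mu=e^{mz}$. From here on, the rows of a partition are numbered from $0$. At the fixed point $\lambda$, the characters of $\mathcal O^{[n]}$, of the ideal at the origin, and of the cotangent space are
\begin{gather*}
V_\lambda=\sum_{j\ge0}\ \sum_{0\le i<\lambda_j}q_1^iq_2^j,\qquad
I_\lambda=1-(1-q_1)(1-q_2)V_\lambda,\\
\Omega_\lambda=\overline V_\lambda+q_1q_2V_\lambda-(1-q_1)(1-q_2)V_\lambda\overline V_\lambda .
\end{gather*}
For a finite sum of monomials with $c\ne0$, put $\sfc(\sum_cn_ce^{cz})=\prod_c(1-m/c)^{n_c}$. The localization formula reduces \eqref{eq:series} to the series
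\begin{equation}\label{eq:F}
\cF(f)=\frac1{\langle1\rangle}\sum_\lambda q^{|\lambda|}\sfc(\Omega_\lambda)f(I_\lambda)\in\Bbbk[m][[q]],\qquad f\in\Lambda .
\end{equation}

\subsection{Chains}

A \emph{chain of length $l$} is a sequence of partitions $\bl=(\lambda^0,\dots,\lambda^l)$ such that
\[
\lambda^i_j-\lambda^{i-1}_j\in\{0,1\},\qquad\lambda^l_{j+1}\le\lambda^0_j\qquad\text{for all }i,j .
\]
For given $l$ and $\lambda^0$ there are finitely many chains. Write $I_i=I_{\lambda^i}$ and $S_i=V_{\lambda^i}-V_{\lambda^{i-1}}$, and put
\begin{align*}
E(\bl)&=\frac{I_l-q_2I_0}{1-q_2}=I_0-(1-q_1)(S_1+\dots+S_l),\\
\Omega(\bl)&=\Omega_{\lambda^0}+\sum_{i=1}^l\overline S_i\bigl(E(\lambda^0,\dots,\lambda^{i-1})-S_i\bigr).
\end{align*}
We identify a set of monomials with its sum.

\begin{lemma}\label{lem:chains}
Let $\bn=(\lambda^1,\dots,\lambda^r)$ be a chain and $E=E(\bn)$. Then $E=A-B$ for disjoint sets $A,B$ of monomials, with the following properties.
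\begin{enumerate}
\item Chains $(\lambda^1,\dots,\lambda^{r+1})$ correspond to subsets $S=S_{r+1}$ of $A$. For such a chain, $\Omega=\Omega(\bn)+\overline S(E-S)$.
\item Chains $(\lambda^0,\dots,\lambda^r)$ correspond to subsets $J=q_1q_2S_1$ of $B$. For such a chain, $\Omega=\Omega(\bn)-J(\overline E+\overline J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As a series in $q_2$, we have $I_\lambda=(1-q_2)\sum_jq_1^{\lambda_j}q_2^j$. Hence
\[
E=\sum_{j\ge0}q_1^{\lambda^r_j}q_2^j-\sum_{j\ge0}q_1^{\lambda^1_j}q_2^{j+1}.
\]
The $j$-th term of the first sum survives cancellation exactly when $j=0$ or $\lambda^r_j<\lambda^1_{j-1}$. This is the condition for adding a box to row $j$ of $\lambda^r$. The $j$-th term of the second sum survives exactly when $\lambda^1_j>\lambda^r_{j+1}$. This is the condition for removing a box from row $j$ of $\lambda^1$. The choices in different rows are independent, which gives both bijections.

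The formula in (1) is the definition. For (2), use
\begin{gather*}
\Omega_{\lambda^1}-\Omega_{\lambda^0}=\overline S_1I_0+q_1q_2S_1\overline I_1,\\
E(\lambda^0,\dots,\lambda^i)-E(\lambda^1,\dots,\lambda^i)=-q_2(1-q_1)S_1 .
\end{gather*}
They give
\[
\Omega-\Omega(\bn)=-q_1q_2S_1\overline I_1-S_1\overline S_1-q_2(1-q_1)S_1\sum_{i=2}^r\overline S_i=-J(\overline E+\overline J).\qedhere
\]
\end{proof}

By (1) and induction, $\Omega(\bl)$ does not contain the monomial $1$. So $\sfc(\Omega(\bl))\in\Bbbk(m)$ is defined. Now divide \eqref{eq:Gamma} by $\Delta$, expand both products, and let $a,b$ be the exponents of the monomials in $A,B$. The result is
\begin{multline}\label{eq:exchange}
\sum_{S\subset A}(-w)^{|S|}\,\sfc\bigl(\overline S(E-S)\bigr)\,f\bigl(E-(1-\mu)S\bigr)\\
=\sum_{J\subset B}(-w)^{|J|}\,\sfc\bigl(-J(\overline E+\overline J)\bigr)\,(\Gamma(w)f)\bigl(E+(1-\overline\mu)J\bigr).
\end{multline}

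\subsection{The equation}

Fix $r\ge2$. To a chain of length $r$, attach the rank-one classes $I_0$ and
\[
D_i=I_{i-1}-(1-q_2)S_i\qquad(1\le i\le r).
\]
Then $I_i=q_1I_{i-1}+(1-q_1)D_i$. The class $C=E(\lambda^0,\dots,\lambda^{r-1})-(1-\mu)S_r$ satisfies
\begin{equation}\label{eq:C}
\begin{aligned}
(1-q_2)C&=\mu I_{r-1}-q_2I_0+(1-\mu)D_r\\
&=(\mu q_1^{r-1}-q_2)I_0+\mu(1-q_1)\sum_{i<r}q_1^{r-1-i}D_i+(1-\mu)D_r .
\end{aligned}
\end{equation}
Regard $I_0,D_1,\dots,D_r$ as independent classes of rank one, and define $I_i$ and $C$ by these formulas. The series $(1-\mu)/(1-q_2)$ is a unit of $\Bbbk[m^{\pm1}][[z]]$. So $I_0,D_1,\dots,D_{r-1},C$ are also coordinates. Let $\gamma^C(w)$ be the operator $\gamma(w)$ acting on the last of these coordinates. Put
\[
\varpi(I_0,D_1,\dots,D_r)=(I_1,D_2,\dots,D_r,q_2D_1).
\]
Since $I_1-D_1=q_1(1-q_2)S_1$, the first line of \eqref{eq:C} gives, on a chain,
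\begin{equation}\label{eq:Cpi}
C\circ\varpi=\mu\bigl(E(\lambda^1,\dots,\lambda^r)+(1-\overline\mu)q_1q_2S_1\bigr).
\end{equation}

For a polynomial function $f$ of $I_0,D_1,\dots,D_r$, define
\[
\Psi(y_1,\dots,y_r)(f)=\frac1{\langle1\rangle}\sum_{\bl}q^{|\lambda^0|}\prod_{i=1}^r(-y_i)^{|S_i|}\ \sfc(\Omega(\bl))\,f(I_0,D_1,\dots,D_r).
\]
Fix all partitions but the last, and apply \eqref{eq:exchange} to the sum over the last one. By Lemma~\ref{lem:chains} and \eqref{eq:Cpi},
\[
\Psi(y_1,\dots,y_r)(f)=(1-y_r)\,\Psi(qy_r,y_1,\dots,y_{r-1})\bigl(\varpi^*\gamma^C(y_r)f\bigr).
\]
The factor $q$ appears because the first partition has lost $|J|$ boxes. Write $\Psi(w)=\Psi(w,\dots,w)$. After $r$ such steps we obtain
\begin{equation}\label{eq:generic}
\Psi(w)=(1-w)^r\,\Psi(qw)\circ\bigl(\varpi^*\gamma^C(w)\bigr)^r .
\end{equation}

This equation determines the coefficients of $w,w^2,\dots$ in $\Psi$ from $\Psi(0)$, by a recursion that converges $q$-adically. Since $\Psi(0)$ is given by \eqref{eq:F}, all coefficients of $\Psi$ lie in $\Bbbk[m^{\pm1}]$. We may therefore specialize to
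\begin{equation}\label{eq:resonance}
m=t_2-(r-1)t_1,\qquad\text{that is,}\qquad\mu q_1^{r-1}=q_2 .
\end{equation}
We assume \eqref{eq:resonance} for the rest of the section.

Now $I_0$ disappears from \eqref{eq:C}. Hence $\varpi^*$ and $\gamma^C$ preserve the ring $\cR$ of polynomial functions of $D=(D_1,\dots,D_r)$ over $\Bbbk$. Let $\bV$ be the dual space of $\cR$. Operators on $\cR$ act on $\bV$ by transposition, and maps of the tuples $D$ act by pushforward; we keep the same letters for these actions. Put
\[
\sT=\varpi^r,\qquad\gamma_j=\varpi^{r-j}\gamma^C\varpi^{j-r},\qquad
\widetilde U(w)=\gamma_r(w)\cdots\gamma_1(w),\qquad M=\widetilde U(0).
\]
The map $\sT$ multiplies every $D_i$ by $q_2$, so it commutes with each $\gamma_j$. Equation \eqref{eq:generic} becomes
\begin{equation}\label{eq:difference}
\Psi(w)=(1-w)^r\,\widetilde U(w)\,\sT\,\Psi(qw),\qquad\Psi\in\bV[w][[q]],\qquad\widetilde U(\infty)=1 .
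\end{equation}
Each coefficient of $q$ is a polynomial in $w$ because it is a sum over finitely many chains.

\subsection{The symmetry}

The operator $\gamma_j$ acts on the coordinate $C_j=C\circ\varpi^{j-r}$, with the $D_i$ for $i\ne j$ held fixed. From \eqref{eq:C} and \eqref{eq:resonance},
\begin{equation}\label{eq:Cj}
(1-q_2)C_j=\sR_j-\mu\sL_j,
\end{equation}
where
\[
\sR_j=D_j+(1-q_1)\sum_{i>j}q_1^{j-i}D_i,\qquad
\sL_j=D_j+(1-q_1^{-1})\sum_{i<j}q_1^{j-i}D_i .
\]
Put $\widehat D_r=D_r$ and $\widehat D_i=q_1^{(r-i)/2}(D_i-D_{i+1})$ for $i<r$. Grade $\cR$ by $\deg p_k(\widehat D_i)=k$, and write $\bV=\prod_{d\ge0}\bV_d$ for the dual grading. All our changes of coordinates are linear over $\Bbbk[[z]]$, so they preserve the filtration of $\cR$ by degree. Thus $H_k$, acting on any $C_j$, raises degrees in $\bV$ by at least $k$. In particular $M-1$ raises degrees, and we can define
\[
\beta=\frac{M-1}{M+1},\qquad U(w)=(1-\beta)\widetilde U(w).
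\]

\begin{proposition}\label{prop:symmetry}
We have $U(0)=1+\beta$ and $U(\infty)=1-\beta$. The part of $U$ of degree $0$ is the identity. The part of degree $d$ is a combination of $\xi(w)^d,\xi(w)^{d-2},\dots$ with operator coefficients.
\end{proposition}

\begin{proof}
Everything follows from \eqref{eq:gamma} except the parity of the powers of $\xi$. For $0\le j\le r$, define a map $\iota_j\colon D\mapsto D'$ by
\[
D'_i=q_1^{i-r}\,\overline{\mu\sL_i}\quad(i\le j),\qquad
D'_i=q_1^{i-r}\,\overline{\sR_i}\quad(i>j).
\]
We have $\sR_i-q_1^{-1}\sR_{i+1}=D_i-D_{i+1}=q_1\sL_i-\sL_{i+1}$. Use as coordinates $D_1$ (if $j>0$), $D_r$ (if $j<r$), and the differences $D_i-D_{i+1}$ with $i\ne j$. Then $\iota_j$ sends each coordinate to a monomial times its conjugate. So $\iota_j$ is an involution. Moreover $\iota_0$ conjugates each $\widehat D_i$, so it acts on $\bV_d$ by $(-1)^d$.

The operator $M_j=\gamma_j(0)$ is induced by the map $C_j\mapsto\overline\mu C_j$. By \eqref{eq:Cj}, this map adds $\overline\mu(1-q_2)C_j$ to $D_j$, and its inverse subtracts $(1-q_2)C_j$ from $D_j$. The variable $D_j$ enters $\iota_{j-1}$ only in the $j$-th component, through the term $q_1^{j-r}\overline{D_j}$. Hence $\iota_j=\iota_{j-1}M_j^{-1}$. Taking inverses gives $\iota_j=M_j\iota_{j-1}$. Comparing the $j$-th components of these two formulas, we find
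\[
C_j\circ\iota_{j-1}=\mu q_1^{j-r}q_2^{-1}\,\overline{C_j}.
\]
Thus $\iota_{j-1}$ acts separately on $C_j$ and on $(D_i)_{i\ne j}$. Multiplication by a monomial commutes with $H_k$. Therefore $\iota_{j-1}H_k\iota_{j-1}=(-1)^kH_k$, for $H_k$ acting on $C_j$. By \eqref{eq:gamma},
\[
\gamma_j(1/w)\,\iota_{j-1}=\iota_{j-1}M_j^{-1}\gamma_j(w)=\iota_j\,\gamma_j(w).
\]
Combining these identities gives $\widetilde U(1/w)\iota_0=\iota_r\widetilde U(w)=\iota_0M^{-1}\widetilde U(w)$. At $w=\infty$ this says $\iota_0M\iota_0=M^{-1}$, so $\iota_0\beta\iota_0=-\beta$. Consequently
\[
\iota_0U(1/w)\iota_0=(1+\beta)M^{-1}\widetilde U(w)=U(w).
\]
Since $\xi(1/w)=-\xi(w)$, this is the required parity.
\end{proof}

\section{Ordered products and the weight bound}\label{sec:products}

Iterating \eqref{eq:difference} leads to an infinite ordered product. We show here that its coefficients are multiple $q$-zeta values of the correct weight and parity. Only the conclusion of Proposition~\ref{prop:symmetry} is used.

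Let $\bA=\prod_{d\ge0}\bA_d$ be a complete graded associative $\Q$-algebra. For central variables $\eta_1,\dots,\eta_n$, let $\cE(\eta_1,\dots,\eta_n)$ consist of the sums $\sum_dF_d$ in which $F_d\in\bA_d[\eta_1,\dots,\eta_n]$ has only monomials of total degrees $d,d-2,\dots$. Put
\[
\cG(\bA)=\prod_{d\ge0}\bA_d\otimes\cQ_d\subset\bA[[q]].
\]
Both are rings, and in both an element with degree-zero part $1$ is invertible. We grade $\bA[[s]]$ by giving the central variable $s$ degree $1$.

\begin{lemma}\label{lem:quasi}
Let $F_n\in\cE(\eta_1,\dots,\eta_n)$ for $n\ge0$. Suppose that setting any one variable of $F_n$ equal to $1$ or to $-1$ gives $F_{n-1}$ in the remaining variables, taken in order. Then $F_n(\xi(q),\dots,\xi(q^n))$ converges $q$-adically to an element of $\cG(\bA)$.
\end{lemma}

\begin{proof}
By \eqref{eq:letters}, the polynomials $1,\eta,\sfz_2,\sfz_3,\dots$ form a basis of $\Q[\eta]$ compatible with degree and parity. The $\sfz_s$ vanish at $\eta=\pm1$. Expand $F_n$ in products of these basis elements. The hypothesis says that the basis element $\eta$ never occurs. It also says that the coefficient of $\prod_i\sfz_{s_i}(\eta_{n_i})$, for $n_1>\dots>n_l$, depends only on $(s_1,\dots,s_l)$. In degree $d$, only indices with $\sum s_i\in\{d,d-2,\dots\}$ occur. The limit in degree $d$ is thus a combination of the corresponding $Z(s_1,\dots,s_l)$.
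\end{proof}

We view elements of $\cE(\xi)$ as functions of $w$ through $\xi=\xi(w)$.

\begin{proposition}\label{prop:product}
Let $U\in\cE(\xi)$ have degree-zero part $1$, and suppose $U|_{\xi=\pm1}=1\pm\beta$. Put $M=(1+\beta)/(1-\beta)$ and $\widetilde U=(1-\beta)^{-1}U$. Then the limit
\[
\Pi(w)=\lim_{n\to\infty}\widetilde U(qw)\widetilde U(q^2w)\cdots\widetilde U(q^nw)\prod_{i=1}^n\frac{1-q^iw}{M-q^iw}
\]
exists in $\bA[w][[q]]$, and $\Pi(e^s)\in\cG(\bA[[s]])$.
\end{proposition}

\begin{proof}
The element $\beta$ has only parts of odd degree. Put
\[
Y(w)=1+\beta\xi(w)=(1-\beta)\frac{M-w}{1-w}.
\]
The values of $Y$ commute with one another, and $U(q^nw)\equiv Y(q^nw)$ modulo $q^n$. So the limit exists.

\emph{Step 1: exchanging two factors.}
Introduce a new variable $\eta=\xi(u)$, and put
\[
\Xi=\xi(uM)=\frac{\eta-\beta}{1-\beta\eta},\qquad
h(u)=\frac{Y(uM)}{Y(M/u)}=\frac{1+\beta\eta}{1-\beta\eta}.
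\]
A direct calculation gives $Y(w/u)=(1-\beta\eta)(\xi-\Xi)/(\xi-\eta)$. Divide on the right:
\[
U=Q\cdot(\xi-\Xi)+U[\Xi].
\]
Here $U[\Xi]$ is obtained by writing the powers of $\xi$ on the right and substituting $\Xi$. Put $G=U[\Xi]h^{-1}$, and define $U'$ by
\begin{equation}\label{eq:swap}
U(w)\,Y(w/u)^{-1}=G\,Y(w/u)^{-1}\,U'(w)\,G^{-1}.
\end{equation}
Explicitly,
\[
U'=(1-\beta\eta)\bigl((\xi-\Xi)G^{-1}Q+h\bigr)(1-\beta\eta)^{-1}G .
\]
In degree $d$, the monomials of $\xi-\Xi$ have degrees $d+1,d-1,\dots$, and those of $Q$ have degrees $d-1,d-3,\dots$. Hence $G\in\cE(\eta)$ and $U'\in\cE(\xi,\eta)$.

At $\xi=\pm1$ we have $Y(w/u)=1\pm\beta$, so $U'=1\pm\beta$. At $\eta=\pm1$ we have $G=Y(w/u)=1\mp\beta$, so $U'=U$. The element
\[
B=Y(e^s/u)^{-1}G
\]
lies in the ring $\cE(\eta)$ formed over $\bA[[s]]$, because $u\partial_u\eta=(\eta^2-1)/2$. It equals $1$ at $\eta=\pm1$.

The same construction applies when $U\in\cE(\xi,\eta',\eta'',\dots)$ depends on further variables. It can therefore be iterated, with $\beta$ unchanged.

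\emph{Step 2: a finite product.}
Set $w=e^s$, and define the product, ordered from left to right,
\[
P_n(U)=\prod_{i=1}^nY(q^{i-n-1}w)^{-1}\,U(q^iw).
\]
Take $u=q^n$ and apply \eqref{eq:swap} to the $n-1$ inner pairs $U(q^iw)Y(q^iw/u)^{-1}$. This gives
\begin{equation}\label{eq:Pn}
P_n(U)=B\,P_{n-1}(U')\,G^{-1}U(uw).
\end{equation}

For $P=\sum_jP_js^j$, put $\ev P=\sum_jP_j(\log M)^j$. Then $\ev(PP')=\ev(P\ev P')$. Also $\ev(Pa)=(\ev P)a$ if $a$ is independent of $s$ and commutes with $\beta$. Since $\ev(G^{-1}U(uw))=h(u)$, iterating \eqref{eq:Pn} gives
\begin{equation}\label{eq:evPn}
\ev P_n(U)=F_n(\xi(q),\dots,\xi(q^n))\prod_{i=1}^nh(q^i),\qquad F_n=\ev(B_nB_{n-1}\cdots B_1).
\end{equation}
Here $B_n,\dots,B_1$ come from $n$ successive applications of Step~1, with variables $\eta_n,\dots,\eta_1$. The element $\log M$ has only parts of odd degree, so $F_n\in\cE(\eta_1,\dots,\eta_n)$. Setting $\eta_i=\pm1$ deletes the corresponding application of Step~1. Thus Lemma~\ref{lem:quasi} applies to the $F_n$.

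\emph{Step 3: the limit.}
Work modulo $q^k$, with $n\ge2k$. For $i\le k$ we have $Y(q^{i-n-1}w)\equiv1-\beta$. For $i>k$ we have $U(q^iw)\equiv Y(q^iw)$. Hence
\[
P_n(U)\equiv\Pi(w)\prod_{i=1}^n\frac{Y(q^iw)}{Y(q^{-i}w)} .
\]
The map $\ev$ sends the last product to $\prod_ih(q^i)$. Comparison with \eqref{eq:evPn} gives $\ev\Pi(e^s)\in\cG(\bA)$.

\emph{Step 4: removing the evaluation.}
Apply Step~3 over $\bA[[s']]$ to $U(e^{s'}w)$, which satisfies the hypotheses with the same $\beta$. Its infinite product is
\[
\Pi(e^{s'}w)\prod_{i\ge1}\frac{Y(q^ie^{s'}w)}{Y(q^iw)} .
\]
The evaluation of the second factor commutes with $\beta$. By Lemma~\ref{lem:quasi} it is an invertible element of $\cG(\bA[[s']])$. Writing $\Pi(e^s)=\sum_j\Pi_js^j$, we conclude that
\[
\sum_j\Pi_j\,(s'+\log M)^j\in\cG(\bA[[s']]).
\]
Write the powers of $s'$ on the right and substitute $s'=s-\log M$. This substitution preserves $\cG$ by \eqref{eq:product}, and the result is $\Pi(e^s)$.
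\end{proof}

\section{Proof of Okounkov's conjecture}\label{sec:proof}

We first treat the plane, and then pass to arbitrary surfaces by universality.

\subsection{The plane}

\begin{theorem}\label{thm:plane}
If $f\in\Lambda_W$, then $\cF(f)\in\cQ_W$.
\end{theorem}

\begin{proof}
The space $\cQ_W$ is finite dimensional. It is therefore cut out by rational linear equations, each involving finitely many coefficients of a series. The coefficients of $\cF(f)$ are polynomials in $m$. So it suffices to treat the infinitely many values \eqref{eq:resonance} with $r\ge2$.

Fix $r$, and write $\Psi(0)=\psi=\sum_d\psi_d$ with $\psi_d\in\bV_d[[q]]$. At $w=0$ only constant chains contribute. For these, $\widehat D_r=I_0$ and the other $\widehat D_i$ vanish. Hence the theorem in degree $d$ is equivalent to $\psi_d\in\bV_d\otimes\cQ_d$. This holds for $d=0$. Let $W\ge1$, and assume it for $d<W$.

Equation \eqref{eq:difference} at $w=0$ gives $M\sT\psi=\psi$. Therefore
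\[
\frac{M-x}{1-x}\,\sT\psi=\frac{1-x\sT}{1-x}\,\psi .
\]
Iterating \eqref{eq:difference}, and using that $\sT$ commutes with $\widetilde U$, we obtain
\[
\Psi(w)=\prod_{i\ge1}(1-q^iw)^{r-1}(1-q^iw\sT)\cdot(1-w)^r\,\widetilde U(w)\,\Pi(w)\,\psi .
\]
At each order in $q$, both $\Psi$ and the inverse of the infinite product are polynomials in $w$. It follows that
\begin{equation}\label{eq:pole}
U(e^s)\,\Pi(e^s)\,\psi\quad\text{has a pole of order at most $r$ at $s=0$.}
\end{equation}

Let $\bA_d$ be the space of operators of degree $d$ on $\bV$. The function $\xi(e^s)$ is odd and has a simple pole. Propositions~\ref{prop:symmetry} and~\ref{prop:product} therefore give
\[
U(e^s)\Pi(e^s)=\sum_{d\ge0}\ \sum_{j\ge-d}\Theta_{d,j}s^j,\qquad\Theta_{d,j}\in\bA_d\otimes\cQ_{d+j}.
\]
Take $k=r+1$. By \eqref{eq:pole}, the coefficient of $s^{-k}$ in degree $W+k$ vanishes. So
\begin{equation}\label{eq:recursion}
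\Theta_{k,-k}\,\psi_W=-\sum_{d<W}\Theta_{W+k-d,-k}\,\psi_d\ \in\ \bV_{W+k}\otimes\cQ_W .
\end{equation}

The operator $\Theta_{k,-k}$ can be computed on the associated graded ring of $\cR$. There, the coefficients in our changes of coordinates are replaced by their values at $z=0$. In particular
\[
C_1=\frac m{t_2}D_1+\frac{t_1}{t_2}(D_2+\dots+D_r).
\]
Moreover $\Theta_{k,-k}$ is the coefficient of $s^{-k}$ in $\sK^{(r)}(-m/s)\cdots\sK^{(1)}(-m/s)$, where $\sK^{(j)}$ acts on $C_j$.

Evaluate \eqref{eq:recursion} on $g(D_1)$, for $g\in\Lambda_{W+k}$. The operators $\sK^{(j)}$ with $j\ge2$ fix this function. With $\theta=t_2/m$, we get $\cF(\sK_k^\theta g)\in\cQ_W$, where
\[
(\sK_k^\theta g)(I)=\sK_k\bigl[C\mapsto g(\theta C+(1-\theta)I)\bigr]\Big|_{C=I}.
\]
The map $\sK_k^\theta$ from degree $W+k$ to degree $W$ has matrix entries in $\Q[\theta]$. It equals $\sK_k$ at $\theta=1$. Our value of $\theta$ is transcendental over $\Q$, since $r\ge2$. By Lemma~\ref{lem:onto}, the image of $\sK_k^\theta$ and $p_1^W$ span $\Bbbk\otimes\Lambda_W$. Finally $\cF(p_1^W)=0$, because $p_1(I_\lambda)=0$ for every $\lambda$. This completes the induction.
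\end{proof}

\subsection{Arbitrary surfaces}

Write $[\,\cdot\,]_j$ for the part of cohomological degree $2j$. Grothendieck--Riemann--Roch gives
\begin{align}
\ch_k(L^{[n]})&=-\sum_{j=2}^{k+2}\frac1{j!}\,\sigma_{p_j}\bigl([\ch(L)\td(X)]_{k+2-j}\bigr),\label{eq:GRR1}\\
\ch_k(\cT(\cM))&=\sum_{j=2}^{k+2}\sigma_{v_j}\bigl([\ch(\cM)\td(X)]_{k+2-j}\bigr).\label{eq:GRR2}
\end{align}
Here $v_j\in\Lambda_j$ is the coefficient of $z^j$ in $1-C\overline C$. It vanishes for odd $j$.

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
We use the recursion of Ellingsrud, G\"ottsche and Lehn \cite[Sections~1--3]{EGL}. The nested Hilbert scheme $X^{[n,n+1]}=\mathbb P(\cI_n)$ has a tautological line bundle $\mathcal L$ and proper maps
\[
\rho\colon X^{[n,n+1]}\to X^{[n+1]},\qquad\rho'\colon X^{[n,n+1]}\to X^{[n]}\times X .
\]
They satisfy $\rho_*1=n+1$ and $\rho'_*c_1(\mathcal L)^j=(-1)^jc_j(-\cI_n)$. On $X^{[n,n+1]}\times X$, one has $\cI_{n+1}=\cI_n-\mathcal L\otimes\mathcal O_{\mathrm{diag}}$ in $K$-theory. These constructions and identities are equivariant.

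By Riemann--Roch for the diagonal, $\rho^*\sigma_f(\alpha)-\sigma_f(\alpha)$ is $\alpha$ times a universal polynomial in $c_1(\mathcal L)$, $\ch(\cI_n)$, $c_1(X)$ and $c_2(X)$. So an integral of a product of classes $\sigma$ over $X^{[n+1]}$ is a universal combination of such integrals over $X^{[n]}$, where we allow $\sigma_1(\alpha)=\int_X\alpha$. By \eqref{eq:GRR2} and induction, each coefficient of $\langle\prod_i\sigma_{f_i}(\alpha_i)\rangle'$ is a universal polynomial in the numbers
\begin{equation}\label{eq:numbers}
\int_Xc_1(X)^ac_2(X)^bc_1(\cM)^c\prod_{i\in P}\alpha_i,\qquad P\subset\{1,\dots,N\}.
\end{equation}
This polynomial is multilinear in the $\alpha_i$. Odd classes introduce only the Koszul signs of the reorderings.

It remains to show that these polynomials satisfy the linear equations defining $\cQ_W$. Let $X$ be a disjoint union of $\nu$ planes, with independent weights $t_1,t_2,m$ on each. Let each $\alpha_i$ be an arbitrary rational constant on each component. The localization sum factors over the components. So the equations hold for this $X$, by Theorem~\ref{thm:plane} and \eqref{eq:product}.

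For this $X$, each number \eqref{eq:numbers} is the sum over the components of a Laurent monomial in $c_1,c_2,m,\alpha_1,\dots,\alpha_N$, and these monomials are distinct. The monomial $1$ gives $\int_Xc_2=\nu$. The differentials of the other monomials are linearly independent over $\Q$. By the Jacobian criterion, any finite collection of their sums is algebraically independent for large $\nu$. Since $\nu$ takes infinitely many values, the equations hold identically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Expand each factor by \eqref{eq:GRR1} and apply Theorem~\ref{thm:universal}. Each term lies in some $\cQ_{W'}$ with $W'\le W$. If $L^{\otimes2}=K_X$, then $\ch(L)\td(X)$ is the $\widehat A$-class, whose parts $[\,\cdot\,]_j$ vanish for odd $j$. In that case only $j\equiv k\pmod2$ occurs in \eqref{eq:GRR1}, so $W'\equiv W\pmod2$.
\end{proof}

Using \eqref{eq:GRR2} in the same way gives the membership and weight assertions of \cite[Conjecture~1]{WZ}.

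\begin{corollary}\label{cor:tangent}
The series $\bigl\langle\prod_i\ch_{k_i}^{L_i}\prod_j\ch_{l_j}(T_{X^{[n]}})\bigr\rangle'$ lies in $\cQ_W+\cQ_{W-1}$, where $W=\sum_i(k_i+2)+\sum_j(2\lfloor l_j/2\rfloor+2)$.
\end{corollary}

\section{From surfaces to threefolds}\label{sec:threefolds}

We construct a wall-crossing operator $\exp\cD$ and read off the nature of its coefficients from Theorem~\ref{thm:plane}. We then apply it to $\C^3$.

\subsection{Two framings of one quiver}

Consider a space $V$ of dimension $n$ with three endomorphisms $B_1,B_2,B_3$, a vector $\mathsf i$, and possibly a covector $\mathsf j$. If $x_1,\dots,x_n$ are the weights of $V$, give the matrix entries of $B_k$, $\mathsf i$, $\mathsf j$ the weights
\[
x_i-x_j-t_k,\qquad x_i-a,\qquad-a-x_i .
\]
Let $\cN_n^+$ be the smooth moduli space of data in which $\mathsf i$ generates $V$. Let $\cN_n^-$ be that of data in which $\mathsf j$ generates $V^*$. Let $\kappa$ be a further variable. For a polynomial $f$ in $\ch_0,\ch_1,\dots$, put
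\[
\cZ^\pm(f)=\sum_{n\ge0}q^n\int_{\cN_n^\pm}f(V)\,e\bigl(T\cN_n^\pm\otimes e^\kappa\bigr).
\]
The coefficients are polynomials in $\kappa$. We use two framings.

\emph{The threefold framing} has $a=0$ and no covector. Then $\cN_n^-$ is empty for $n>0$, so $\cZ^-(f)=f(0)$. The Hilbert scheme of $\C^3$ is the critical locus of $\tr B_3[B_1,B_2]$ in $\cN_n^+$. For
\begin{equation}\label{eq:CY}
\kappa=t_1+t_2+t_3,
\end{equation}
the differential of this function is an invariant section of $T^*\cN_n^+\otimes e^{-\kappa}$. The resulting virtual tangent characters are those of \cite{MNOP}. Since $\dim\cN_n^+=2n^2+n$, we get $\cZ^+(f)=\langle f(\mathcal O^{[n]})\rangle_3$ under \eqref{eq:CY}.

\emph{The surface framing} has a covector, and $a=(t_1+t_2)/2$. Consider the critical scheme of $\tr B_3([B_1,B_2]+\mathsf{ij})$ in $\cN_n^+$. On it, $B_3$ commutes with $B_1,B_2$ and kills $\mathsf i$, so $B_3=0$. The remaining equation defines the smooth scheme $(\C^2)^{[n]}$. Under \eqref{eq:CY}, the excess bundle is its cotangent bundle twisted by $e^{-\kappa}$. All dimensions are even. Hence $\cZ^+$ is the series \eqref{eq:series} for $\C^2$, with $m=\kappa$ and
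\[
V=(q_1q_2)^{1/2}V_\lambda=\frac{1-I_\lambda}{4\sinh(t_1z/2)\sinh(t_2z/2)} .
\]
Transposition identifies $\cN_n^-$ with $\cN_n^+$ and replaces $V$ by $V^*$. Give $\ch_k$ weight $k+2$. For $f$ homogeneous of weight $W$, and under \eqref{eq:CY}, Theorem~\ref{thm:plane} now gives
\begin{equation}\label{eq:input}
\cZ^-(f)=(-1)^W\cZ^+(f),\qquad\cZ^+(f)/\cZ^+(1)\in\cQ_W .
\end{equation}

\subsection{The wall-crossing operator}

Let $\kappa$ be generic again. Put
\[
\omega(x)=\frac x{x+\kappa}\prod_{k=1}^3\frac{x-t_k+\kappa}{x-t_k}.
\]
For the threefold and surface framings, put respectively
\[
\phi(x)=\frac{x+\kappa}x,\qquad\phi(x)=\frac{x^2-(a-\kappa)^2}{x^2-a^2}.
\]
Let $\phi_V(x)=\phi(x)\prod_j\omega(x-x_j)\omega(x_j-x)$. The coefficients of its expansion at infinity are universal polynomials in the $\ch_k(V)$. A linear functional $h$ on polynomials in $y_1,\dots,y_d$ therefore defines an operator
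\begin{equation}\label{eq:Dh}
(\cD_hf)(V)=h\Bigl([u^{-1}]\ f\Bigl(V+\sum_ie^{(u+y_i)z}\Bigr)\prod_i\phi_V(u+y_i)\Bigr).
\end{equation}
Here $[u^{-1}]$ refers to the expansion at $u=\infty$. Only the values of $h$ on translation-invariant symmetric polynomials matter.

\begin{proposition}\label{prop:wall}
There are functionals $h_d$ in $d$ variables, with values in $\Q(t_1,t_2,t_3)[\kappa^{\pm1}]$ and independent of the framing, such that
\[
\cZ^+=\cZ^-\circ\exp\cD,\qquad\cD=\sum_{d\ge1}q^d\cD_{h_d}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to toric varieties.}
Add a fourth endomorphism $\Phi$, with weights $x_i-x_j+\kappa$. Let $\widetilde\cN_n^\pm$ be the enlarged moduli spaces, and let $\mathcal A$ be the bundle formed by the original arrows. The infinitesimal action of $\Phi$ on these arrows is a section of $\mathcal A\otimes e^\kappa$. By stability, its zero scheme is $\{\Phi=0\}=\cN_n^\pm$. The excess bundle is $(\mathcal A/\End V)\otimes e^\kappa=T\cN_n^\pm\otimes e^\kappa$. So the coefficient of $q^n$ in $\cZ^\pm(f)$ is the integral of $f(V)e(\mathcal A\otimes e^\kappa)$ over $\widetilde\cN_n^\pm$.

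For $\zeta\in\mathbb R^n$ and $S\subset\{1,\dots,n\}$, write $\zeta_S=\sum_{i\in S}\zeta_i$. Suppose $\zeta_S\ne0$ for all nonempty $S$. Let $\mathcal Y_\zeta$ be the quotient of the space of all arrows by the diagonal torus of $GL(V)$, with stability $\zeta$. It is a smooth toric variety. Martin's formula \cite[Theorem~B]{Ma} states that
\[
\int_{\widetilde\cN_n^\pm}P=\frac1{n!}\int_{\mathcal Y_{\pm(1,\dots,1)}}P\prod_{i\ne j}(x_i-x_j)
\]
for symmetric polynomials $P$. Its proof uses a closed embedding and a flag bundle, both equivariant for the compact torus. It therefore applies to localized integrals when the fixed loci are compact; compare \cite{HP}. Here they are compact, because every oriented cycle of arrows has nonzero weight.

Put
\[
J_\zeta(f)=\int_{\mathcal Y_\zeta}f(V)\,e(\mathcal A\otimes e^\kappa)\prod_{i\ne j}(x_i-x_j).
\]
The integrand, divided by the product of the weights of all matrix entries, is
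\begin{equation}\label{eq:integrand}
f(V)\,\omega'(0)^n\prod_i\phi(x_i)\prod_{i\ne j}\omega(x_i-x_j).
\end{equation}

\emph{Step 2: one wall.}
View the matrix entries as the edges of a directed graph on $\{0,1,\dots,n\}$. An edge from $j$ to $i$ has weight $x_i-x_j+c$, where $x_0=0$. Temporarily give each edge its own generic constant $c$, leaving the integrand unchanged. The fixed points of $\mathcal Y_\zeta$ are then the spanning trees for which $\zeta$ is a positive combination of the forms $x_i-x_j$ of the edges. The coefficient of an edge is $\pm\zeta_S$, where $S$ is the set that the edge cuts off from $0$. The sign is positive when the edge points into $S$.

Let $\zeta$ cross the wall $\zeta_S=0$ at a general point, with $\zeta_S$ increasing. The trees that appear or disappear consist of an admissible tree on $S$, an admissible tree on its complement, and one edge joining them. Those whose joining edge points into $S$ appear, and the others disappear.

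Fix the two subtrees and write $x_i=u+y_i$ for $i\in S$, with one $y_i$ equal to zero. The signed sum of the localization contributions over the joining edges is the sum of all finite residues in $u$. It is thus the coefficient of $u^{-1}$ at infinity. This coefficient is polynomial in the constants of the joining edges. Summing over the subtrees gives an identity between integrals over toric varieties, in which we may restore the original constants.

By the factorized form of \eqref{eq:integrand}, the jump of $J_\zeta(f)$ is $J_{\zeta'}(\cD_hf)$. Here $\zeta'$ consists of the coordinates outside $S$. The functional $h$ is given by integration over the toric variety of the graph on $S$. It depends only on the chamber of $(\zeta_i)_{i\in S}$ in the hyperplane $\zeta_S=0$, and not on the framing.

\emph{Step 3: averaging.}
Let $\tau_1,\dots,\tau_n$ be independent and uniformly distributed in $(0,1)$. Put $\zeta_i=s-\tau_i$, and let $\cZ_s(f)$ be the sum over $n$ of $q^n/n!$ times the expectation of $J_\zeta(f)$. Then $\cZ_0=\cZ^-$ and $\cZ_1=\cZ^+$.

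Almost surely the walls are crossed one at a time. The wall of $S$ is crossed when $s$ is the mean of $(\tau_i)_{i\in S}$, and the other $\tau_i$ are independent of these. Step~2 therefore gives
\[
\cZ_s=\cZ_0+\int_0^s\cZ_{s'}\circ\sum_{d\ge1}q^d\cD_{h_d(s')}\,ds' .
\]
Each $h_d(s')$ is a combination of finitely many fixed functionals, with bounded real coefficients depending on $s'$. It does not depend on the framing.

\emph{Step 4: commutators.}
Let $h,h'$ be functionals in variables $y,y'$. The products $\cD_h\cD_{h'}f$ and $\cD_{h'}\cD_hf$ are the two iterated residues, in $u$ and $u'$, of one expression. That expression is a polynomial times a power series in $u^{-1}$, $u'^{-1}$ and $(u-u')^{-1}$. Only its part of total degree $-2$ contributes, and this part is a finite sum. The two iterated residues differ by the residue along $u=u'$. Hence $[\cD_h,\cD_{h'}]=\pm\cD_{h''}$, where
\[
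h''(P)=(h\otimes h')\Bigl([v^{-1}]\,P(v+y,y')\prod_{i,j}\omega(v+y_i-y'_j)\,\omega(y'_j-y_i-v)\Bigr).
\]
This formula does not involve $\phi$. By Magnus's expansion \cite{Mag}, the equation of Step~3 is solved by the exponential of a series of integrals of iterated commutators. The series is finite at each order in $q$. This produces functionals $h_d$ independent of the framing.

\emph{Step 5: the coefficient ring.}
Use the threefold framing. Let $P$ be a translation-invariant symmetric polynomial in $d$ variables, and write it as $f(\sum_ie^{y_iz})$. Then \eqref{eq:Dh} gives $(\cD_{h_d}f)(0)=d\kappa\,h_d(P)$. So the coefficient of $q^d$ in $\cZ^+(f)=(e^{\cD}f)(0)$ expresses $d\kappa\,h_d(P)$ through $\cZ^+$ and $h_1,\dots,h_{d-1}$. By induction, $h_d(P)\in\Q(t_1,t_2,t_3)[\kappa^{\pm1}]$. We extend $h_d$ to all polynomials by symmetrizing and subtracting the mean of the $y_i$ from each variable.
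\end{proof}

\subsection{The coefficients of the operator}

By Proposition~\ref{prop:wall} we may impose \eqref{eq:CY}, and we do so from now on. Then $\sum_k(\kappa-t_k)^2=\kappa^2+\sum_kt_k^2$. So the even function $\omega(x)\omega(-x)$ is $1+O(x^{-4})$. Consequently
\[
\log\phi_V(u)=\sum_{j\ge0}\varphi_ju^{-j-1},
\]
where $\varphi_j$ is the corresponding coefficient of $\log\phi$ plus a linear combination of $\ch_{j-3},\ch_{j-5},\dots$.

Introduce variables $g_0,g_1,\dots$, and put
\[
\fh(g_0,g_1,\dots)=\sum_{d\ge1}q^d\,h_d\Bigl(\exp\sum_{i=1}^d\sum_{k\ge0}g_k\frac{y_i^k}{k!}\Bigr).
\]
Write $\partial_i=\partial/\partial\ch_i$. Taylor's formula turns \eqref{eq:Dh} into
\begin{equation}\label{eq:density}
\cD=[u^{-1}]\,\fh\bigl(g(u),g'(u),g''(u),\dots\bigr),\qquad
g(u)=\sum_{i\ge0}\frac{u^i}{i!}\partial_i+\sum_{j\ge0}\varphi_ju^{-j-1},
\end{equation}
with all $\partial_i$ placed to the right of all $\varphi_j$.

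Let $\nabla=\sum_kg_{k+1}\partial/\partial g_k$. Constants and elements of the image of $\nabla$ contribute nothing to \eqref{eq:density}. Say that $g_{k_1}\cdots g_{k_n}$ has \emph{level} $e=\sum_\alpha(k_\alpha+2)-1$. Let $\fg_e$ be the finite-dimensional space of polynomials of level $e$, modulo the image of $\nabla$. We obtain components $\fh_e\in\fg_e[[q]]$ and a decomposition $\cD=\sum_{e\ge1}\cD_e$.

A monomial of level $e$ contributes to $\cD_e$ terms $\varphi_{j_1}\cdots\varphi_{j_l}\partial_{i_1}\cdots\partial_{i_{l'}}$ with
\begin{equation}\label{eq:count}
\sum i-\sum(j+1)-\sum k=-1,\qquad e=\sum k+2l+2l'-1 .
\end{equation}
Thus $\cD_1$ is a multiple of the constant $\varphi_0$. For $e\ge2$, every term has $l'\ge1$.

\begin{proposition}\label{prop:odd}
Let $e\ge2$. Then $\fh_e\in\fg_e\otimes\cQ_e$, and $\fh_e=0$ if $e$ is even.
\end{proposition}

\begin{proof}
Use the surface framing. Then $\phi$ is even, so $\varphi_0=\varphi_2=0$. Also $\varphi_1=-\kappa t_3\ne0$, and $\varphi_j$ has only parts of weights $j-1,j-3,\dots$. By \eqref{eq:count}, we have $\sum(i+2)-\sum(j-1)=e$. Hence $\cD_1=0$, and $\cD_e$ lowers weight by $e,e+2,\dots$.

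Let $f$ be homogeneous of weight $e$. Then $\cD_ef$ is a constant, and only terms with every $j$ equal to $1$ contribute to it. These terms define a linear map
\[
\fg_e\to\{\text{polynomials of weight $e$ in the }\partial_i\},\qquad
P\mapsto[u^{-1}]\,P(g(u),g'(u),\dots),
\]
where now $g(u)=\sum_iu^i\partial_i/i!+\varphi_1u^{-2}$.

We claim that this map is injective. Represent a nonzero element by a polynomial whose part $P_n$ with the largest number $n$ of factors is not in the image of $\nabla$. Put
\[
\delta P_n=\sum_k(-\nabla)^k\,\frac{\partial P_n}{\partial g_k}.
\]
Integration by parts shows that the part of the image with $n-1$ factors is $\varphi_1\nabla\delta P_n$, evaluated at $g_i=\partial_i$. If it vanishes, then $\delta P_n$ is constant. Since $e\ge2$, this constant is zero. But $nP_n\equiv g_0\,\delta P_n$ modulo the image of $\nabla$, which is a contradiction. So the constants $\cD_ef$ determine $\fh_e$ linearly.

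For $f$ of weight $e$, Proposition~\ref{prop:wall} reads
\begin{equation}\label{eq:solve}
\cZ^+(1)\,\cD_ef=\cZ^+(f)-\cZ^-\bigl(\exp(\cD_2+\dots+\cD_{e-1})f\bigr).
\end{equation}
By \eqref{eq:input}, \eqref{eq:product} and induction on $e$, we get $\cD_ef\in\cQ_e$. Hence $\fh_e\in\fg_e\otimes\cQ_e$.

Equation \eqref{eq:solve} also shows that the relation $\cZ^+=\cZ^-\circ\exp\cD$ determines all $\fh_e$ with $e\ge2$. Let $\iota$ act by $(-1)^W$ in weight $W$. Then $\cZ^\pm\circ\iota=\cZ^\mp$, so also $\cZ^+=\cZ^-\circ\exp(-\iota\cD\iota)$. Since $-\iota\cD_e\iota=(-1)^{e+1}\cD_e$, uniqueness gives $\fh_e=(-1)^{e+1}\fh_e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threefold}]
First let $Y=\C^3$, and use the threefold framing. The operator $\cD_1$ is a scalar, and the other $\cD_e$ kill constants. So $\langle1\rangle_3=\exp\cD_1$, and Propositions~\ref{prop:wall} and~\ref{prop:odd} give
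\begin{equation}\label{eq:final}
\langle f(\mathcal O^{[n]})\rangle'_3=\bigl(\exp(\cD_3+\cD_5+\cdots)f\bigr)(0).
\end{equation}
The coefficients of $\cD_e$ lie in $\cQ_e$.

Now give $\ch_k$ weight $2k+3$. Then $\varphi_j$ has weight at most $2j$. By \eqref{eq:count}, each term of $\cD_e$ with $e\ge3$ lowers this weight by at least
\[
\sum(2i+3)-\sum2j=e+\sum k+l'-1\ge e .
\]
So $\cD_{e_1}\cdots\cD_{e_l}f=0$ whenever $\sum e_j$ exceeds the weight of $f$. This proves the theorem for $\C^3$ and trivial line bundles.

For toric $Y$, the virtual localization sum is a product over the fixed points $p\in Y$ of sums for $\C^3$ \cite{MNOP}. The character of $L^{[n]}$ is $\sum_pL|_p\otimes V_p$. So $\ch_k^L$ is a combination of the $\ch_j(V_p)$ with $j\le k$, and the general case follows by expanding the product.
\end{proof}

\section{Examples: low-degree calculations}\label{sec:examples}

We compute the first Chern class from the operator $\cD$ in both dimensions. We then show that the weight in Theorem~\ref{thm:surface} cannot be lowered.

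\subsection{The first Chern class}

Put $\delta_3=(t_1+t_2)(t_1+t_3)(t_2+t_3)/(t_1t_2t_3)$. For $\C^3$, one has $\langle1\rangle_3=\prod_n(1-q^n)^{n\delta_3}$ by \cite{MNOP}. Write $\fh_1=A(q)g_0$. Then $\kappa A=\log\langle1\rangle_3$, so
\[
\kappa\,qA'(q)=-\delta_3Z(3).
\]
By \eqref{eq:count}, only monomials with $\sum k\le1$ contribute to $\cD\ch_1$. Those with $\sum k=1$ lie in the image of $\nabla$. Since $\fh$ depends on $q$ and $g_0$ only through $qe^{g_0}$, we obtain
\[
(\cD-\cD_1)\ch_1=[u^{-2}]\,A\bigl(q\phi(u)\bigr).
\]
For the threefold framing, \eqref{eq:final} gives
\[
\langle\ch_1^{\mathcal O}\rangle'_3=-\frac{\kappa\delta_3}2\Bigl(q\frac{d}{dq}-1\Bigr)Z(3).
\]
At $(t_1,t_2,t_3)=(1,2,4)$, the coefficient of $q^2$ is $-1575/8$. This agrees with the sum over the three plane partitions of size two. For the surface framing, \eqref{eq:input} and \eqref{eq:solve} give
\[
\bigl\langle\ch_1^{K^{1/2}}\bigr\rangle'=\frac{\varphi_1}2\,qA'(q)=\frac{(t_1+t_2)(m-t_1)(m-t_2)}{2t_1t_2}\,Z(3).
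\]
This recovers the one-point formula of Carlsson and Okounkov \cite{CO}. It has the parity required by Theorem~\ref{thm:surface}.

\subsection{Sharpness for surfaces}

Take $X=\C^2$, $L=K_X^{1/2}$, $m=0$ and $t_1,t_2>0$. Then $\sfc(\Omega_\lambda)=1$. At the fixed point $\lambda$, the value of $\ch_k^L$ is at least a positive constant times $|\lambda|^{(k+2)/2}$. For $0<q<1$, Jensen's inequality bounds $\langle\prod_i\ch_{k_i}^L\rangle'$ below by a positive multiple of $Z(2)^{W/2}$. This grows like $(1-q)^{-W}$ as $q\to1$. Every multiple $q$-zeta value of smaller weight is $O((1-q)^{1-W})$. So the weight is exactly $W$ for every choice of $k_1,\dots,k_N$.

\end{document}
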